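# A white noise principle for posterior distributions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The contraction rate of a posterior distribution can be computed in the Gaussian white noise model. For every prior on densities bounded above and below, contraction at a given rate with exponential tails holds in density estimation if and only if it holds in white noise. No smoothness, entropy or prior mass condition is needed, and no logarithmic factor is lost. The principle extends to regression and log-density models, and it solves a problem on sieve priors left open by Gao and Zhou. Under a third moment condition that is sharp up to a logarithm, posterior draws have asymptotically the same frequentist law in the given model and in a Gaussian one.

## 1. Introduction

Many of the sharpest results on nonparametric posteriors are available only in the white noise model, where the likelihood factorizes over coordinates. This raises a basic question: if a prior achieves a contraction rate in white noise, does the same prior achieve it in density estimation or regression, and conversely? We show that it does, for an arbitrary prior, when contraction is understood with exponential tails.

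Specifically, let $\mathcal F$ be the set of densities on a probability space that take values in a fixed interval $[a_0,b_0]\subset(0,\infty)$. Let $\Pi$ be any prior on $\mathcal F$, and let $\|\cdot\|$ be the $L^2$ norm. We prove that the bound
$$
\mathbb E_{f_0}\Pi\big(\|f-f_0\|>r\mid \text{data}\big)\le e^{-cnr^2}\qquad\text{for all } r\ge M\varepsilon_n \tag{1}
$$
holds for $n$ independent observations from $f_0$ if and only if it holds, with other constants $c$ and $M$, for $f_0$ observed in white noise of size $n^{-1/2}$. Nothing is assumed about the smoothness of $f_0$, the entropy of the support, or the prior mass near $f_0$.

Contraction rates have been obtained in two main ways. The first is the prior mass and testing method of Barron, Schervish and Wasserman (1999) and Ghosal, Ghosh and van der Vaart (2000). It applies to many models, but its conditions are only sufficient, and it often loses a logarithm. The second is direct calculation with Bayes' formula, as in Hoffmann, Rousseau and Schmidt-Hieber (2015). It gives exact rates but is tied to the Gaussian likelihood.

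Gao and Zhou (2016) made this trade-off explicit. They designed a block prior for which the first method is exact. They also showed, by the second method, that a simple sieve prior is exact in the Gaussian sequence model, and left open whether this remains true elsewhere. Later general theorems, such as those of Gao, van der Vaart and Zhou (2020) and Han (2021), cover priors of prescribed hierarchical forms. Our result removes the trade-off. A direct calculation in white noise becomes a theorem in the other models, and a logarithmic loss in (1), if it is real in one model, is real in all of them.

Asymptotic equivalence in Le Cam's sense [Brown and Low (1996), Nussbaum (1996)] does not give such a principle. It needs smoothness above $1/2$ [Brown and Zhang (1998)]. Even when it holds, it does not control the posterior at a fixed truth, as Proposition 4.2 shows. Yoo, Rivoirard and Rousseau (2017) reduce regression to a perturbed white noise model for one spike and slab prior, and point out that no general translation theorem is available. Naulet (2022) notes that even this reduction is unclear for density estimation.

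The closest methods come from other fields. Lindeberg's replacement argument proves universality of free energies, that is, expected logarithms of marginal likelihoods; see Chatterjee (2006), Korada and Montanari (2011) and Guionnet et al. (2023). Zou and Reeves (2026) develop a general Gaussian comparison of this kind. They deduce that the posterior mean squared error and variance agree asymptotically with those of a Gaussian model. Our Theorem 2.3 belongs to this line. It bounds the total variation distance between the laws of posterior draws, under a hypothesis in one model only.

Theorems 2.1 and 2.2 are of a different kind, because the two models need not be close. Their starting point is the tensorization of the "less noisy" order of information theory [Körner and Marton (1977), Sutter and Renes (2014), Polyanskiy and Wu (2017)], of which Lemma 5.1 is a variant. The use of fractional powers of the marginal likelihood goes back to Walker (2004). The difficulty is that a posterior is a ratio of two marginal likelihoods, each of which may change by an exponentially large factor from one model to the other. We compare only the numerators, and tie both denominators to a single deterministic integral of the prior.

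The paper is organized as follows. Section 2 states the general theorems. Section 3 applies them to density estimation, regression, sieve priors and credible sets. Section 4 discusses unbounded priors, sharpness and limitations. The proofs are in Section 5.

### 1.1. Notations

Let $(T,\mu)$ be a probability space with $L^2(\mu)$ separable. We write $\|\cdot\|_q$ for the $L^q(\mu)$ norm and $\|\cdot\|=\|\cdot\|_2$. The parameter set $\mathcal F$ is a Borel subset of $L^2(\mu)$, and $f_0\in\mathcal F$ is the truth. We put $g=f-f_0$ and $g'=f'-f_0$, and assume $\|g\|_\infty\le R$ on $\mathcal F$. The expectation $\mathbb E$ is taken under $f_0$.

For a measure $\nu$, we write $\nu[w]=\int w\,d\nu$, and $w\nu$ is the measure with density $w$. The divergences are $H^2(P,Q)=\int(\sqrt p-\sqrt q)^2$ and $D(P,Q)=\int p\log(p/q)$. Constants $c,C$ may change from line to line. They are uniform in $f_0$ whenever the constants in the assumptions are.

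## 2. Main results

### 2.1. Background

A *model* is a family $\{P_f:f\in\mathcal F\}$ of mutually absolutely continuous laws, with jointly measurable likelihood ratios $L_f=dP_f/dP_0$, where $P_0=P_{f_0}$. We observe $X_1,\dots,X_n$ i.i.d. from $P_0$. In *white noise at level $t$* we observe $Y=f_0+t^{-1/2}\dot W$, where $W$ is isonormal on $L^2(\mu)$. The marginal likelihoods of a finite measure $\nu$ are
$$
Z_n(\nu)=\int\prod_{i\le n}L_f(X_i)\,d\nu(f),\qquad Z^W_t(\nu)=\int e^{\sqrt t\,W(g)-t\|g\|^2/2}\,d\nu(f).
$$
Given a prior $\Pi$ and a function $V\ge0$ on $\mathcal F$, define
$$
\mathcal M_n(V)=\mathbb E\int e^{V}d\Pi(f\mid X^n),\qquad \mathcal M^W_t(V)=\mathbb E\int e^{V}d\Pi(f\mid Y).
$$

A *rate* is a nonincreasing function $\varepsilon(t)\to0$ such that $t\varepsilon(t)^2$ is nondecreasing and at least one. We say that $\Pi$ *contracts exponentially* at rate $\varepsilon$ if, for some $\lambda,C>0$ and all large $n$,
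$$
\mathcal M_n(\lambda n\|g\|^2)\le\exp\big(Cn\varepsilon(n)^2\big). \tag{2}
$$
In white noise, $n$ is replaced by $t$. By Markov's inequality and integration of tails, (2) is equivalent to (1) with $\varepsilon_n=\varepsilon(n)$.

### 2.2. Transfer of contraction rates

For a probability measure $\nu$ on $\mathcal F$, put $P_\nu=\int P_f\,d\nu$ and $g_\nu=\int g\,d\nu$. The following conditions involve constants $a,b>0$ and a bounded function $\tau\ge0$ on $\mathcal F$. They are required for all $f$ and all $\nu$.

- **(C1)** $\mathbb EL_f^{-1}\le1+b\|g\|^2$.
- **(C2)** $H^2(P_0,P_\nu)\ge a\|g_\nu\|^2-\nu[\tau]$.
- **(C3)** $D(P_0,P_\nu)\le b\|g_\nu\|^2+\nu[\tau]$.

They concern a single observation and do not involve the prior.

**Theorem 2.1.** *Assume (C1). For every $\lambda>0$ there is $\gamma>0$, depending only on $\lambda,b,R$, such that the following hold for every $n$, every prior on $\mathcal F$ and every measurable $V\ge\lambda n\|g\|^2$.*

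1. *Under (C2), $\ \mathcal M_n(\gamma V)\le2\,\mathcal M^W_{an}(V+2n\tau)$.*
2. *Under (C3), $\ \mathcal M^W_t(\gamma V)\le2\,\mathcal M_n(V+2n\tau)$ whenever $8bn\le t\le16bn$.*

**Remark 2.1.** The prior may depend on $n$. The function $V$ may include the dimension of $f$, its number of nonzero coefficients, or a smoothness norm. Bounds on the complexity of the posterior therefore transfer together with its radius.

When $P_f$ is affine in $f$, one can often take $\tau=0$. For other models, $\tau$ is of third order. Put
$$
\kappa(f)=\|g\|_3^3,\qquad \omega(z)=\max(z,1/z)-1,\qquad \Gamma(f,f')=\mathbb E(L_f-1)(L_{f'}-1).
$$
Let $I$ be a bounded, symmetric, nonnegative bilinear form on $L^2(\mu)$. We call the model *regular with information $I$* if
$$
\mathbb E\,\omega(L_f)^3\le C\kappa(f),\qquad |\Gamma(f,f')-I(g,g')|\le C\{\kappa(f)+\kappa(f')\}. \tag{3}
$$
We call it *nondegenerate* if, in addition, $I(u,u)\ge c\|u\|^2$ on the span of $\mathcal F-f_0$, and $c\|f-f'\|\le H(P_f,P_{f'})\le C\|f-f'\|$ on $\mathcal F$.

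**Lemma 2.1.** *A regular model satisfies (C1) and (C3) with $\tau=C\kappa$. If it is nondegenerate, it also satisfies (C2) with $\tau=C\kappa$.*

On a compact parameter set, the term $\tau$ can be removed.

**Theorem 2.2.** *Let the model be regular and nondegenerate, let $a,b$ be given by Lemma 2.1, and let $\mathcal F$ be compact in $L^\infty(\mu)$. For all $\lambda,C_0>0$ there are $\gamma,c,C>0$ with the following property. If*
$$
\Pi(\|g\|\le c)\ge e^{-cn},\qquad V\ge\lambda n\|g\|^2,\qquad \Pi[e^V]\le e^{C_0n},
$$
*then $\mathcal M_n(\gamma V)\le C\mathcal M^W_{an}(V)$, and $\mathcal M^W_t(\gamma V)\le C\mathcal M_n(V)$ for $8bn\le t\le16bn$.*

For a fixed prior, the two theorems give the white noise principle.

**Corollary 2.1.** *Suppose that (C1)–(C3) hold with $\tau=0$, or that the model and $\mathcal F$ are as in Theorem 2.2. For every prior $\Pi$ on $\mathcal F$ and every rate $\varepsilon$, the prior contracts exponentially at rate $\varepsilon$ in the model if and only if it does so in white noise. The "if" part also holds under (C1) and (C2) alone, with $\tau=0$.*

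### 2.3. Equivalence of posterior draws

A regular model has a Gaussian companion, whose likelihood ratio for one observation is $\exp\{W_I(g)-I(g,g)/2\}$. Here $W_I$ is a centered Gaussian process with covariance $I$. When $I$ is the inner product of $L^2(\mu)$, $n$ such observations amount to white noise at level $n$. The companion is regular with the same information; see Section 5.1.

Let $\mathcal L_{n,m}$ be the joint law, under $f_0$, of $m$ conditionally independent draws from the posterior based on $n$ observations.

**Theorem 2.3.** *Consider two regular models with the same information, and mark the second by a prime. There is a constant $K$ such that, for all $n$, $m$ and all priors on $\mathcal F$,*
$$
\|\mathcal L_{n,m}-\mathcal L'_{n,m}\|_{\rm TV}\le Km^3\Delta_n,\qquad \Delta_n=\mathbb E\log\int e^{Kn\kappa}\,d\Pi(f\mid X'^n).
$$
*In particular, for every measurable $N\subset\mathcal F$, this distance is at most*
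$$
K^2m^3\,n\sup_N\kappa+m\,\mathbb E\Pi(N^c\mid X^n)+m\,\mathbb E\Pi(N^c\mid X'^n). \tag{4}
$$

**Remark 2.2.** The quantity $\Delta_n$ refers to one model only, which may be the Gaussian one. By (4), it is also enough that both posteriors contract in $L^3$ at some rate $o(n^{-1/3})$. A crude rate thus suffices to transfer finer properties, in any loss.

## 3. Applications

To verify (3), we use the following criterion. Suppose that $L_f-1=Ag+r_f$, where $A$ is a bounded linear map from $L^q(\mu)$ to $L^q(P_0)$ for $q=2,3$, and that
$$
\|\omega(L_f)\|_{L^3(P_0)}\le C\|g\|_3,\qquad \|r_f\|_{L^{3/2}(P_0)}\le C\|g\|_3^2. \tag{5}
$$
Put $I(u,v)=\mathbb E(Au)(Av)$. Then $\Gamma(f,f')-I(g,g')=\mathbb E\,r_f(L_{f'}-1)+\mathbb E(Ag)r_{f'}$, so (3) follows from Hölder's inequality.

### 3.1. Density estimation

First let $f$ be the density itself, with $0<a_0\le f\le b_0$. Then
$$
\mathbb EL_f^{-1}-1=\int\frac{g^2}{f}\,d\mu\le\frac{\|g\|^2}{a_0},\qquad \frac{\|g_\nu\|^2}{4b_0}\le H^2(P_0,P_\nu)\le D(P_0,P_\nu)\le\frac{\|g_\nu\|^2}{a_0}.
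$$
Thus (C1)–(C3) hold with $\tau=0$. The same calculation applies to binary regression, where the covariate $x$ has law $\mu$ and the success probability is $f(x)\in[a_0,1-a_0]$. Corollary 2.1 gives the result announced in the introduction.

**Theorem 3.1.** *In these two models, every prior has the same exponential contraction rates as in white noise, at every truth.*

Two other parametrizations are common. In the *log-density model*, $p_f=e^f/\int e^fd\mu$ and $\int f\,d\mu=0$. Take $Au=u-\int up_{f_0}d\mu$. Then $|r_f|\le C(g^2+\|g\|^2)$ and $\omega(L_f)\le C(|g|+\|g\|)$, so (5) holds. The information is the covariance under $p_{f_0}$. The model is nondegenerate because the densities are bounded above and below, and the functions in $\mathcal F$ have mean zero.

In the *root-density model*, $f=2\sqrt p$ with $a_0\le p\le b_0$. Take $Au=2u/f_0$ and $r_f=g^2/f_0^2$. The information is the inner product of $L^2(\mu)$, and $H(P_f,P_{f'})=\|f-f'\|/2$. The Gaussian companion is Nussbaum's white noise model.

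### 3.2. Regression

We observe pairs $(x,y)$ with $x\sim\mu$ and $y=f(x)+\xi$. The noise is independent of $x$, and has mean zero, variance $\sigma^2<\infty$ and density $e^{-v}$, with $v''$ bounded. Gaussian and logistic noise are examples.

Since $\int e^{-v(z-u)}dz=1$, we have $\mathbb Ee^{uv'(\xi)}\le e^{Cu^2}$ for all real $u$. Moreover, $L_f=\exp\{g(x)v'(\xi)+O(g(x)^2)\}$. Hence (5) holds with $Au=u(x)v'(\xi)$, and $I(u,u)=J\|u\|^2$ with $J=\mathbb Ev'(\xi)^2$.

Given $x$, the means of $y$ under $P_\nu$ and $P_0$ differ by $g_\nu(x)$. By the Cauchy–Schwarz inequality, $g_\nu(x)^2$ is at most $4\sigma^2+2R^2$ times the squared Hellinger distance between the conditional laws. So (C2) holds with $\tau=0$. Applying (C1) and (C2) with an arbitrary element of $\mathcal F$ as the truth shows that the model is nondegenerate.

**Theorem 3.2.** *In the log-density, root-density and regression models, every prior on a compact subset of $L^\infty(\mu)$ has the same exponential contraction rates as in white noise. In regression, the white noise rates carry over for every prior on a bounded subset of $L^\infty(\mu)$.*

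For example, $\mathcal F$ may be a Hölder ball of any positive exponent, in any dimension.

### 3.3. The sieve prior

Let $f=\sum_j\theta_j\phi_j$ in the trigonometric basis of $L^2[0,1]$, with the constant function left out in the log-density model. Let $E_\alpha(Q)=\{f:\sum_jj^{2\alpha}\theta_j^2\le Q^2\}$.

Theorem 4.4 of Gao and Zhou (2016) concerns the following prior $\bar\Pi$. Draw $k$ from $\pi$, where $e^{-Cj}\le\pi(j)\le Cc^j$ for some $c<1$. Given $k$, draw $\sqrt n\theta_1,\dots,\sqrt n\theta_k$ independently from a positive density $\rho$ with
$$
|\log\rho(x)-\log\rho(y)|\le C(1+|x-y|), \tag{6}
$$
and put $\theta_j=0$ for $j>k$. As they do for their block prior, we condition on a constraint set. We take $\mathcal F=\{f:\sum_j\log(1+j)|\theta_j|\le B\}$, which is compact in $L^\infty$, and $\Pi=\bar\Pi(\cdot\mid\mathcal F)$.

**Theorem 3.3.** *Let $\alpha>1/2$ and $Q>0$. In the log-density and regression models there is $M>0$ such that, for all large $n$,*
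$$
\mathbb E\,\Pi\big(k+n\|f-f_0\|^2>Mn^{1/(2\alpha+1)}\mid X^n\big)\le\exp\big(-n^{1/(2\alpha+1)}\big),
$$
*uniformly over $f_0\in E_\alpha(Q)$ with $\sum_j\log(1+j)|\theta_{0j}|\le B/2$.*

This gives both the dimension bound and the exact adaptive rate that were left open. The usual prior mass condition fails here by a power of $n$. For Laplace $\rho$ and $f_0\ne0$, small balls around $f_0$ have prior mass at most $e^{-c\sqrt n}$.

### 3.4. Credible sets

**Theorem 3.4.** *Consider the root-density or regression model on $[0,1]$, with $\mathcal F\subset E_\alpha(Q)$ and $\alpha>3/2$. Let $\varepsilon_n=n^{-\alpha/(2\alpha+1)}(\log n)^d$ for some $d\ge0$, and let $\Pi_n$ be any priors with $\Pi_n(\|g\|\le\varepsilon_n)\ge e^{-Cn\varepsilon_n^2}$. For every $m$, the laws of $m$ posterior draws in the model and in its white noise companion have total variation distance tending to zero.*

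*Proof.* By (C1) and $\log^2z\le(z-1)^2/z$, the first two moments of $-\log L_f$ are $O(\|g\|^2)$ in both models. Their Hellinger distances are equivalent to $\|\cdot\|$, and the $\varepsilon$-entropy of $\mathcal F$ is $O(\varepsilon^{-1/\alpha})$. Theorem 2.1 of Ghosal, Ghosh and van der Vaart (2000) therefore shows that both posteriors concentrate on $N=\{\|g\|\le M\varepsilon_n\}$.

Splitting the Fourier series at frequency $\|g\|^{-1/\alpha}$ gives $\|g\|_\infty\le C\|g\|^{1-1/(2\alpha)}$. Thus $n\sup_N\kappa\le Cn\varepsilon_n^{3-1/(2\alpha)}\to0$, and (4) applies. ∎

Consequently, any credible set computed from $m$ posterior draws has asymptotically the same coverage and size in the two models. Also, for any sets $B_n$, each moment of $\Pi_n(B_n\mid\text{data})$ differs between the models by $o(1)$. In particular, the posterior rank of the true value of a real functional is asymptotically uniform in one model if and only if it is so in the other.

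If both posteriors contract in supremum norm at the rate $n^{-\alpha/(2\alpha+1)}$ up to logarithms, then (4) requires only $\alpha>1$.

## 4. Discussion

### 4.1. Priors on unbounded sets

White noise results are usually stated for priors on all of $L^2(\mu)$. They survive conditioning on $\mathcal F$, after which the theorems of Section 2 apply.

**Proposition 4.1.** *Let $\Pi$ be a prior on $L^2(\mu)$. Suppose that $V\ge\lambda t\|g\|^2$, $\mathcal M^W_t(V)\le e^A$ and $\mathbb E\Pi(\mathcal F\mid Y)\ge1/2$. Then $\Pi(\cdot\mid\mathcal F)$ satisfies $\mathcal M^W_t(\gamma V)\le e^{C(A+1)}$, where $\gamma,C>0$ depend only on $\lambda$.*

### 4.2. Le Cam equivalence is not enough

If $\|g\|_\infty\le C\varepsilon$ on $\mathcal F$, Theorem 2.3 gives equivalence of posterior draws as soon as $n\varepsilon^3\to0$. This is sharp up to a logarithm.

**Proposition 4.2.** *Let $\varepsilon\to0$ and $n\varepsilon^3/\log n\to\infty$. There are finite sets $\mathcal F_n$ of densities on $[0,1]$, containing $f_0=1$ and within $2\varepsilon$ of it in supremum norm, and priors on them, with two properties.*

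1. *Density estimation and white noise at level $n$, restricted to $\mathcal F_n$, are asymptotically equivalent in Le Cam's sense.*
2. *Under $f_0$, the laws of one posterior draw in the two models are at total variation distance at least $1/2-o(1)$.*

### 4.3. What is not covered

Corollary 2.1 concerns contraction with the tails in (1), and makes no claim about weaker forms of contraction. The proofs use independent observations, so spectral density estimation is not included. The example in Proposition 4.2 does not lie in a fixed smoothness ball. We do not know the smallest $\alpha$ for which Theorem 3.4 holds.

## 5. Proofs of main results

### 5.1. Two preliminary facts

*Expansion.* Let $\psi(z)$ be $z^s$ with $0<s<1$, or $\log z$, or $1/z$. The remainder of its second order Taylor polynomial at $1$ is at most $C\omega(z)^3$. On $[1/2,2]$ this follows from $|z-1|\le\omega(z)$. Elsewhere $\omega(z)\ge1$, and every term is $O(\omega(z)^2)$.

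For a probability measure $\nu$, the variable $\ell=\nu[L]=dP_\nu/dP_0$ has mean one. Since $\omega^3$ is convex,
$$
\mathbb E\psi(\ell)=\psi(1)+\tfrac12\psi''(1)\iint\Gamma\,d\nu\,d\nu+O\big(\nu[\mathbb E\omega(L)^3]\big). \tag{7}
$$
In white noise at a bounded level $\delta$, we have $\Gamma=e^{\delta\langle g,g'\rangle}-1$ and $\mathbb E\omega(L_f)^3\le C\delta^{3/2}\|g\|^3$. Hence, uniformly in $\nu$,
$$
\mathbb EZ^W_\delta(\nu)^s=1-\tfrac12s(1-s)\delta\|g_\nu\|^2+O(\delta^{3/2}). \tag{8}
$$
The same formulas, with $I$ in place of $\delta\langle\cdot,\cdot\rangle$, and the inequality $\|g\|\le\|g\|_3\le R$ show that the Gaussian companion satisfies (3).

*Replacement.* Let $L,L'$ be the likelihood ratio processes of two models, and let $w$ be a bounded positive function. Suppose that $\mathbb E(\nu[L])^s\le c\,\mathbb E(\nu[wL'])^s$ for all finite measures $\nu$. Then independent copies satisfy
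$$
\mathbb E\big(\nu[L^1\cdots L^N]\big)^s\le c^N\,\mathbb E\big(\nu[w^NL'^1\cdots L'^N]\big)^s. \tag{9}
$$
To see this, replace one factor at a time, conditioning on the others and absorbing them into $\nu$. The same argument works with $\log$ in place of the power and $c=1$. Note also that the product of $N$ independent white noise likelihood ratios at level $t/N$ is distributed as one at level $t$.

### 5.2. Proof of Theorem 2.1

The first lemma compares numerators.

**Lemma 5.1.** *Assume (C1), and let $0<s\le1/2$ with $sbR^2\le\log2$. For every finite measure $\nu$ on $\mathcal F$:*

1. *under (C2), $\ \mathbb EZ_n(\nu)^s\le2\,\mathbb EZ^W_{an}(e^{2n\tau}\nu)^s$;*
2. *under (C3), $\ \mathbb EZ^W_t(\nu)^s\le2\,\mathbb EZ_n(e^{2n\tau}\nu)^s$ for $t\ge8bn$.*

*Proof.* The inequalities $1+s\log z\le z^s\le1-2s+2s\sqrt z$ give, for every probability measure $\nu$,
$$
sH^2(P_0,P_\nu)\le1-\mathbb E(\nu[L])^s\le sD(P_0,P_\nu). \tag{10}
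$$
By convexity and (C1), $D(P_0,P_\nu)\le bR^2$. Jensen's inequality then gives $1/2\le e^{-sbR^2}\le\mathbb E(\nu[L])^s\le1$. Hence, for any finite measure $\nu$, the sequence $u_k(\nu)=\mathbb EZ_k(\nu)^s$ satisfies
$$
u_k/2\le u_{k+1}\le u_k. \tag{11}
$$

Let $\tilde L$ be the likelihood ratio of a thinned observation, which is seen with probability $q$ and is otherwise missing. Thus $\tilde L=1$ with probability $1-q$. Below, $n$ and $t$ are fixed, $N\to\infty$ and $q=O(1/N)$. All error terms are uniform over probability measures $\nu$. Tilting $\nu$ by $e^{q\tau}$ and normalizing changes $g_\nu$ and $\nu[\tau]$ by $O(1/N)$.

For part 1, take $q=n/(2N)$ and $\delta=an/N=2aq$. By (10) and (C2),
$$
\mathbb E(\nu[\tilde L])^s\le1-sqa\|g_\nu\|^2+sq\,\nu[\tau].
$$
By (8),
$$
\mathbb EZ^W_\delta(e^{q\tau}\nu)^s\ge1-sqa\|g_\nu\|^2+sq\,\nu[\tau]-O(N^{-3/2}).
$$
Both sides are homogeneous in $\nu$, so (9) applies with $c=1+O(N^{-3/2})$. It gives
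$$
\mathbb Eu_S(\nu)\le(1+o(1))\,\mathbb EZ^W_{an}(e^{n\tau/2}\nu)^s,
$$
where $S$ is binomial with parameters $N$ and $q$. Since $\mathbb ES=n/2$, we have $\mathbb P(S\le n)\ge1/2$. By (11), the left side is at least $u_n(\nu)/2$. Let $N\to\infty$.

For part 2, take $q=2n/N$ and $\delta=t/N\ge4bq$. By (8), (10) and (C3),
$$
\mathbb EZ^W_\delta(\nu)^s\le1-sqb\|g_\nu\|^2+O(N^{-3/2}),\qquad \mathbb E(\nu[e^{q\tau}\tilde L])^s\ge1-sqb\|g_\nu\|^2-O(N^{-2}).
$$
Now (9) gives $\mathbb EZ^W_t(\nu)^s\le(1+o(1))\,\mathbb Eu_S(e^{2n\tau}\nu)$. By (11), $u_S\le2^{(n-S)_+}u_n$. Finally,
$$
\mathbb E2^{(n-S)_+}\le1+2^n(1-q/2)^N\le1+(2/e)^n\le2.\qquad∎
$$

The second lemma passes between numerators and posteriors. It holds in any experiment. Write $\mathbf L_f$ for the likelihood ratio of the whole data, and $Z$ and $\mathcal M$ for the associated functionals. The measure $\Pi$ need not be normalized or have bounded support.

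**Lemma 5.2.** *Let $\beta>0$ and $\Lambda=\Pi[e^{-\beta\|g\|^2}]$.*

1. *If $KU\ge\beta\|g\|^2$ with $K>0$, and $0<s\le1/(K+2)$, then $\mathbb EZ(e^U\Pi)^s\le\Lambda^s\mathcal M(U)$.*
2. *If $\mathbb E\mathbf L_f^{-1}\le e^{\beta\|g\|^2}$ for all $f$, then $\mathbb EZ(\Pi)^{-1}\le\Lambda^{-1}$. Moreover, for $V\ge0$ and $s>0$,*
$$
\mathcal M\Big(\frac{sV}{1+s}\Big)\le\big\{\Lambda^{-s}\,\mathbb EZ(e^V\Pi)^s\big\}^{1/(1+s)}.
$$

*Proof.* Let $m=Z(e^U\Pi)/Z(\Pi)\ge1$. By Jensen's inequality, the posterior mean of $e^{-\beta\|g\|^2}\ge e^{-KU}$ is at least $m^{-K}$. Therefore
$$
Z(e^U\Pi)\le Z(e^{-\beta\|g\|^2}\Pi)\,m^{K+1}.
$$
The first factor has mean $\Lambda$. Hölder's inequality gives
$$
\mathbb EZ(e^U\Pi)^s\le\Lambda^s\big(\mathbb Em^{s(K+1)/(1-s)}\big)^{1-s}\le\Lambda^s\,\mathbb Em,
$$
because $s(K+1)\le1-s$. This proves part 1.

For part 2, let $\tilde\Pi=\Lambda^{-1}e^{-\beta\|g\|^2}\Pi$, which is a probability measure. Then $Z(\Pi)=\Lambda\,\tilde\Pi[\mathbf Le^{\beta\|g\|^2}]$, and convexity of $1/z$ gives $\mathbb EZ(\Pi)^{-1}\le\Lambda^{-1}$. With $\gamma=s/(1+s)$, Jensen's and Hölder's inequalities give
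$$
\mathcal M(\gamma V)\le\mathbb E\Big(\frac{Z(e^V\Pi)}{Z(\Pi)}\Big)^\gamma\le\big\{\mathbb EZ(e^V\Pi)^s\big\}^{1/(1+s)}\big\{\mathbb EZ(\Pi)^{-1}\big\}^{\gamma}.\qquad∎
$$

*Proof of Theorem 2.1.* By monotone convergence, we may assume that $V$ is bounded. Put
$$
\beta=16bn,\qquad K=\frac{16b}{\lambda},\qquad s=\min\Big\{\frac1{K+2},\frac{\log2}{bR^2}\Big\},\qquad\gamma=\frac s{1+s}.
$$
The hypothesis of Lemma 5.2(2) holds in the model by (C1). It holds in white noise at any level $t\le16bn$, where $\mathbb E\mathbf L_f^{-1}=e^{t\|g\|^2}$.

For part 1, Lemma 5.1(1) and Lemma 5.2(1) with $U=V+2n\tau$ give
$$
\mathbb EZ_n(e^V\Pi)^s\le2\,\mathbb EZ^W_{an}(e^U\Pi)^s\le2\Lambda^s\mathcal M^W_{an}(U).
$$
Insert this into Lemma 5.2(2). The factor $\Lambda^s$ cancels, and $\mathcal M_n(\gamma V)\le2\mathcal M^W_{an}(U)$ follows because the right side is at least one. Part 2 is the same argument with the experiments exchanged and Lemma 5.1(2) in place of Lemma 5.1(1). ∎

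### 5.3. Proofs of Lemma 2.1, Theorem 2.2 and Corollary 2.1

*Proof of Lemma 2.1.* By (3) and (7),
$$
H^2(P_0,P_\nu)=\tfrac14I(g_\nu,g_\nu)+O(\nu[\kappa]),\qquad D(P_0,P_\nu)=\tfrac12I(g_\nu,g_\nu)+O(\nu[\kappa]). \tag{12}
$$
Likewise, $\mathbb EL_f^{-1}=1+I(g,g)+O(\kappa)$. Since $\kappa\le R\|g\|^2$, the three conditions follow. ∎

*Proof of Theorem 2.2.* Keep $\beta,s,\Lambda$ from the proof of Theorem 2.1. Write $Z,\mathcal M$ for the experiment on the right side of the desired inequality, and $Z',\mathcal M'$ for the one on the left. If the latter is white noise, regard it as $n$ observations at level $t/n\in[8b,16b]$. In either case, its Hellinger distance for one observation is equivalent to $\|\cdot\|$ on $\mathcal F$.

Let $A_0=\{\|g\|_\infty\le\eta\}$. On this set $\tau\le C\eta\|g\|^2$, so we may fix $\eta$ such that $2n\tau\le V/2$ there. For $0<\vartheta\le1/2$, Lemmas 5.1 and 5.2(1) give
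$$
\mathbb EZ'(1_{A_0}e^{\vartheta V}\Pi)^s\le2\,\mathbb EZ(e^V\Pi)^s\le2\Lambda^s\mathcal M(V).
$$

By compactness, $\|g\|$ is bounded away from zero outside $A_0$. Partition the complement into finitely many sets $A_1,\dots,A_{N_0}$ of small diameter. Since Hellinger balls are convex, we can arrange that $H^2(P_0,P_\nu)\ge c_1>0$ for every probability measure $\nu$ carried by one of these sets. Applying (10) to the $n$ observations in turn gives, for $j\ge1$,
$$
\mathbb EZ'(1_{A_j}e^{\vartheta V}\Pi)^s\le\big(\Pi[e^{\vartheta V}]e^{-c_1n}\big)^s\le e^{s(\vartheta C_0-c_1)n}.
$$
Take $\vartheta\le c_1/(2C_0)$, and take $c$ so small that $\Lambda\ge e^{-(c+16bc^2)n}\ge e^{-c_1n/2}$. The last display is then at most $\Lambda^s$. By subadditivity of $z^s$,
$$
\mathbb EZ'(e^{\vartheta V}\Pi)^s\le(N_0+2)\Lambda^s\mathcal M(V).
$$
Lemma 5.2(2) completes the proof, with $\gamma=\vartheta s/(1+s)$. ∎

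*Proof of Corollary 2.1.* Apply Theorem 2.1 or 2.2 with $V$ a multiple of $n\|g\|^2$. For the converse direction, take $n=\lfloor t/(8b)\rfloor$. The definition of a rate makes $\varepsilon(ct)$ and $\varepsilon(t)$ comparable for fixed $c$. Contraction in either experiment puts $f_0$ in the support of $\Pi$, so the prior mass condition of Theorem 2.2 holds for large $n$. ∎

### 5.4. Proof of Theorem 2.3

Write $\nu_L=L\nu/\nu[L]$ for the posterior after one observation. The $j$th *hybrid* consists of $j$ observations from the first model and $n-j$ from the second. Let $\Pi_j$ be its posterior, and let $F_j(\nu)$ be the expected logarithm of its marginal likelihood.

*Step 1: one observation.* In either model, for every probability measure $\nu$,
$$
\mathbb E\,\nu_L[\kappa]\ge c\,\nu[\kappa]. \tag{13}
$$
Indeed, if $\nu[\kappa]>0$, put $\tilde\nu=\kappa\nu/\nu[\kappa]$. Then $\nu_L[\kappa]=\nu[\kappa]\,\tilde\nu[L]/\nu[L]$. The last ratio has mean at least $\exp\{\mathbb E\log\tilde\nu[L]-\mathbb E\log\nu[L]\}\ge e^{-bR^2}$.

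By (12), $|\mathbb E\log\nu[L]-\mathbb E\log\nu[L']|\le C\nu[\kappa]$. By Jensen's inequality and (13),
$$
\mathbb E\log\nu[e^{C_1\kappa}L']-\mathbb E\log\nu[L']\ge C_1c\,\nu[\kappa].
$$
For large $C_1$, it follows that $\mathbb E\log\nu[L]\le\mathbb E\log\nu[e^{C_1\kappa}L']$. This extends to finite measures by scaling, and it also holds with $L$ and $L'$ exchanged. Replacement now gives
$$
F_0(e^{-C_1n\kappa}\nu)\le F_j(\nu)\le F_0(e^{C_1n\kappa}\nu),\qquad0\le j\le n.
$$

*Step 2: all hybrids are localized.* Let $K\ge1+C_1$. By Step 1 and Jensen's inequality,
$$
\begin{aligned}
\mathbb E\,\Pi_j[n\kappa]&\le F_j(e^{n\kappa}\Pi)-F_j(\Pi)\\
&\le\mathbb E\log\Pi_0[e^{(1+C_1)n\kappa}]-\mathbb E\log\Pi_0[e^{-C_1n\kappa}]\le2\Delta_n.
\end{aligned}
$$
Let $\nu_j$ be the posterior based on the $n-1$ observations common to hybrids $j-1$ and $j$. By (13),
$$
\mathbb E\,\nu_j[\kappa]\le C\Delta_n/n. \tag{14}
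$$

*Step 3: the effect of one replacement.* Let $G(\nu)=\int\varphi\,d\nu^{\otimes m}$, where $|\varphi|\le1$. This is a polynomial in $\nu$. At any probability measure, its $i$th derivative has norm at most $m^i$ with respect to the variation norm $\|\cdot\|_1$. We claim that
$$
|\mathbb EG(\nu_L)-\mathbb EG(\nu_{L'})|\le Cm^3\nu[\kappa]. \tag{15}
$$
Put $h=L-1$, $\bar h=\nu[h]$, $\zeta=(h-\bar h)\nu$ and $w=\nu[\omega(L)]$. Then
$$
\nu_L=\nu+\frac{\zeta}{1+\bar h},\qquad|\bar h|\le w,\qquad\|\zeta\|_1\le2w,\qquad\frac1{1+\bar h}\le1+w.
$$
If $w\le1$, the increment $\nu_L-\nu$ has norm at most $4w$. It differs from $\zeta$ by at most $4w^2$, and from $(1-\bar h)\zeta$ by at most $4w^3$. Taylor's formula along the segment from $\nu$ to $\nu_L$ gives
$$
G(\nu_L)=G(\nu)+G'(\nu)\big((1-\bar h)\zeta\big)+\tfrac12G''(\nu)(\zeta,\zeta)+O(m^3w^3).
$$
This remains true if $w>1$, since every term is then $O(m^2w^2)$.

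By (3), $\mathbb Ew^3\le C\nu[\kappa]$. Also $\mathbb E\zeta=0$. The expectations of the two quadratic terms are integrals of $\Gamma$ with respect to $\nu\otimes\nu$, against weights of size $O(m^2)$ that do not depend on the model. The kernels $\Gamma$ of the two models differ by at most $C\{\kappa(f)+\kappa(f')\}$. This proves (15).

Apply (15) to $\nu=\nu_j$, use (14), and sum over $j=1,\dots,n$. Enlarging $K$ if necessary gives the first assertion.

For (4), apply the first assertion to $\Pi(\cdot\mid N)$, for which $\Delta_n\le Kn\sup_N\kappa$. This conditioning moves each posterior by $\Pi(N^c\mid\text{data})$ in total variation. If $\Pi(N)=0$, the bound is trivial. ∎

### 5.5. Proof of Theorem 3.3

We first work in white noise at level $t=an$. The prior density of $\sqrt t\theta_j$ again satisfies (6), and we still call it $\rho$. Condition (6) implies that $\rho$ is bounded and that $\rho(u)\ge e^{-C(1+|u|)}$. Put
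$$
k_n=\lceil n^{1/(2\alpha+1)}\rceil,\qquad u_j=\sqrt t\,\theta_{0j},\qquad\Xi=\prod_{j\le k_n}\rho(u_j),\qquad V=\lambda(k+t\|g\|^2),
$$
where $\lambda\le1/32$. With independent standard normal variables $W_j$,
$$
Z^W_t(e^V\bar\Pi)=\sum_k\pi(k)e^{\lambda k}\prod_{j\le k}A_j(\lambda)\prod_{j>k}B_j,
$$
where
$$
A_j(\lambda)=\int\rho(u_j+y)e^{W_jy-(1/2-\lambda)y^2}dy,\qquad B_j=e^{-W_ju_j-(1/2-\lambda)u_j^2}.
$$

We need three bounds. First,
$$
\mathbb E\sqrt{B_j}\le e^{-u_j^2/16}\le\min\big\{1,C\sqrt{\rho(u_j)}\big\}.
$$
Second, (6) gives $A_j(\lambda)\le C\rho(u_j)e^{2(|W_j|+C)^2/3}$, so $\mathbb E\sqrt{A_j(\lambda)}\le C\sqrt{\rho(u_j)}$.

Third, Hölder's inequality gives $A_j(\lambda)\le A_j(0)^{1-8\lambda}A_j(1/8)^{8\lambda}$. Here $\mathbb EA_j(0)=1$ and $A_j(1/8)\le Ce^{2W_j^2/3}$. By the Cauchy–Schwarz and Jensen inequalities,
$$
\mathbb E\sqrt{A_j(\lambda)}\le\big\{\mathbb EA_j(1/8)^{1/4}\big\}^{16\lambda}\le e^{C\lambda}.
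$$

Use the bounds involving $\rho(u_j)$ for $j\le k_n$, and the others for $j>k_n$. Since $\pi$ decays geometrically, for small $\lambda$ we obtain
$$
\mathbb E\sqrt{Z^W_t(e^V\bar\Pi)}\le C^{k_n}\sqrt\Xi\sum_k\sqrt{\pi(k)}\,e^{C\lambda k}\le e^{Ck_n}\sqrt\Xi. \tag{16}
$$

Now consider the set
$$
S=\{k=k_n,\ |\sqrt t\theta_j-u_j|\le1\text{ for all }j\le k_n\}.
$$
By (6), $\bar\Pi(S)\ge e^{-Ck_n}\Xi$. On $S$ we have $t\|g\|^2\le k_n+tQ^2k_n^{-2\alpha}\le Ck_n$. Also $S\subset\mathcal F$ for large $n$, because $k_n\log(1+k_n)/\sqrt n\to0$. Hence $\bar\Pi[1_{\mathcal F}e^{-t\|g\|^2}]\ge e^{-Ck_n}\Xi$. Apply Lemma 5.2(2) to $1_{\mathcal F}\bar\Pi$, with $\beta=t$ and $s=1/2$. Together with (16), it shows that $\Pi$ satisfies
$$
\mathcal M^W_t(V/3)\le e^{Ck_n}.
$$

It remains to transfer this bound. Since $\sum_j|\theta_{0j}|$ is bounded, $\bar\Pi(S)\ge e^{-C\sqrt n}$. It follows that $\Pi(\|g\|\le c)\ge e^{-cn}$ for each $c>0$ and large $n$, and that $\Pi[e^{V/3}]\le e^{C_0n}$. Theorem 2.2 gives $\mathcal M_n(\gamma(k+n\|g\|^2))\le e^{Ck_n}$ for some $\gamma>0$. Markov's inequality completes the proof. ∎

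### 5.6. Proofs of Propositions 4.1 and 4.2

*Proof of Proposition 4.1.* Put $\Lambda=\Pi[e^{-t\|g\|^2}]$ and $S=\{f\in\mathcal F:V\le A+2\}$. Then $\mathbb E\Pi(S\mid Y)\ge1/2-e^{-2}\ge1/4$, so $\Pi(S\mid Y)\ge1/8$ with probability at least $1/8$.

By Lemma 5.2(2) and Markov's inequality, the events $Z^W_t(\Pi)<\Lambda/32$ and $Z^W_t(1_S\Pi)>32\,\Pi(S)$ each have probability at most $1/32$. Hence $\Pi(S)\ge2^{-13}\Lambda$, and
$$
\Pi[1_{\mathcal F}e^{-t\|g\|^2}]\ge2^{-13}e^{-(A+2)/\lambda}\Lambda.
$$
With $s=1/(2+1/\lambda)$, Lemma 5.2(1) gives $\mathbb EZ^W_t(1_{\mathcal F}e^V\Pi)^s\le\Lambda^se^A$. Now apply Lemma 5.2(2) to $1_{\mathcal F}\Pi$. ∎

*Proof of Proposition 4.2.* Let $\xi_1,\xi_2,\dots$ be functions on $[0,1]$, independent under Lebesgue measure, equal to $2$ with probability $1/3$ and to $-1$ otherwise. For an integer $N$ chosen below, set
$$
\mathcal F^+=\{1+\varepsilon\xi_j:j\le N\},\qquad\mathcal F^-=\{1-\varepsilon\xi_{N+j}:j\le N\}.
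$$
Let $\mathcal F_n=\mathcal F^+\cup\mathcal F^-\cup\{1\}$, and let the prior be uniform on $\mathcal F^+\cup\mathcal F^-$. The functions $g$ in its support are orthogonal and have equal norms. By symmetry, a white noise posterior draw lies in $\mathcal F^+$ with probability $1/2$.

In the density model, the $2N$ likelihood ratios are independent. Put
$$
m_\pm=\int\sqrt{1\pm\varepsilon\xi_1}=1-\varepsilon^2/4\pm\varepsilon^3/8+O(\varepsilon^4).
$$
The likelihood ratio of $1+\varepsilon\xi_j$ is a function $\ell(S_j)$ of the count $S_j=\#\{i:\xi_j(X_i)=2\}$. This count has the binomial mass function $p$ with parameters $n$ and $1/3$. The tilted mass function $\tilde p(k)=p(k)\sqrt{\ell(k)}/m_+^n$ is binomial with parameters $n$ and $1/3+\varepsilon/3+O(\varepsilon^2)$. Let $k_0$ be its mode, so that $\tilde p(k_0)\ge1/(n+1)$, and take $N=\lceil n/p(k_0)\rceil$.

Let $Z_\pm$ be the sum of the likelihood ratios over $\mathcal F^\pm$. With probability at least $1-e^{-n}$, some $S_j$ with $j\le N$ equals $k_0$. In that case
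$$
\sqrt{Z_+}\ge\frac{m_+^n\,\tilde p(k_0)}{p(k_0)}\ge\frac{Nm_+^n}{2n(n+1)}.
$$
On the other hand, $\mathbb E\sqrt{Z_-}\le Nm_-^n$, so $\sqrt{Z_-}\le nNm_-^n$ with probability at least $1-1/n$. Since $(m_+/m_-)^n=\exp\{(1/4+o(1))n\varepsilon^3\}$ exceeds every power of $n$, we get $Z_+/Z_-\to\infty$ in probability. This proves part 2.

For part 1, Stirling's formula gives $\log N=(1/4+o(1))n\varepsilon^2$. For each candidate $1+g\in\mathcal F^+\cup\mathcal F^-$, consider the statistic $n^{-1}\sum_ig(X_i)$ in the density model, and $\int g\,dY$ in white noise. Its mean is $2\varepsilon^2$ under that candidate and $0$ under every other element of $\mathcal F_n$. Its variance is $(2+o(1))\varepsilon^2/n$.

Select a candidate whose statistic exceeds $3\varepsilon^2/2$, and select $1$ if there is none. By Bernstein's inequality, or the Gaussian tail bound, a false candidate passes the threshold with probability at most $\exp\{-(9/16+o(1))n\varepsilon^2\}=o(1/N)$. By Chebyshev's inequality, the true candidate passes it with probability tending to one. Both experiments therefore identify the parameter with uniformly vanishing error. Each can then simulate the other, so their Le Cam distance tends to zero. ∎
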